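\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\ee}{\mathbf e}
\newcommand{\oF}{\mathcal F}
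\newcommand{\oL}{\mathcal L}
\newcommand{\oR}{\mathcal R}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\ep}{\varepsilon}

\title[Stiffness without moments]{Stiffness without moments and the coefficients \\ of products of random matrices modulo one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be a probability measure on $\GL_d(\Z)$ that generates a strongly irreducible semigroup. With no moment assumption, we prove that every $\mu$-stationary probability measure on the torus $\T^d$ is invariant. This settles Furstenberg's stiffness conjecture for arbitrary $\mu$. Under a finite first moment, we show that the coefficients of the associated random product, taken at an irrational vector, converge in law modulo one, and that no weaker moment condition is enough. In contrast with the torus, stiffness without moments fails on finite volume quotients of non-compact simple Lie groups.
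\end{abstract}

\maketitle

\noindent\textbf{Mathematics Subject Classification 2020:} \texttt{60B15, 60B20, 37A17, 11K06}.

\section{Introduction}

Let $d\geq 2$ and let $g_1,g_2,\ldots$ be independent random matrices with a common law $\mu$ on $\GL_d(\R)$. The \textit{coefficients} of the product
$$S_n:=g_n\cdots g_1$$
are the numbers $\lp f,S_nv\rp$ with $f,v\in\R^d$. On a logarithmic scale, they obey analogues of the classical limit theorems, see the books \cite{BL,BQbook}. Dinh, Kaufmann and Wu \cite{DKW} obtained a Berry-Esseen bound and a Local Limit Theorem for $\log|\lp f,S_nv\rp|$. They assumed an exponential moment, and noted that this is more than ought to be needed. How much integrability is really necessary is a recurring question in the whole theory.

We answer this question for the other basic feature of a coefficient, its fractional part. From now on, $\mu$ is carried by $\GL_d(\Z)$ and $f\in\Z^d$. Then $\lp f,S_nv\rp$ modulo one depends only on the image of $S_nv$ in the torus $\T^d:=\R^d/\Z^d$. Its behaviour is governed by the \textit{$\mu$-stationary} measures, that is, the probability measures $\nu$ on $\T^d$ with
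$$\nu=\mu*\nu:=\sum_g\mu(g)\,g_*\nu.$$

Write $\Gamma_\mu$ for the semigroup generated by $\supp\mu$. It is \textit{strongly irreducible} if no finite union of non-zero proper subspaces of $\R^d$ is invariant under it. We say that $\mu$ has a \textit{finite first moment} if $\log\|g\|$ is $\mu$-integrable, and an \textit{exponential moment} if $\|g\|^\ep$ is $\mu$-integrable for some $\ep>0$. A \textit{torsion coset} is the translate of a subtorus of $\T^d$ by a point of finite order.

Furstenberg \cite{Fu98} calls an action \textit{$\mu$-stiff} if all its $\mu$-stationary measures are invariant. He proved that the action of $\SL_d(\Z)$ on $\T^d$ is $\mu$-stiff for certain specially chosen $\mu$, and proposed that this holds for every $\mu$ whose support generates $\SL_d(\Z)$. The conjecture has been proved under an exponential moment \cite{BFLM} and later under a finite first moment \cite{EL}. Our first result establishes it in full, and for many more groups.

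\begin{mainthm}\label{thm:A}
Let $\mu$ be any probability measure on $\GL_d(\Z)$ satisfying one of the following conditions:
\begin{enumerate}
\item[(a)] $\Gamma_\mu$ is strongly irreducible;
\item[(b)] the Zariski closure of $\Gamma_\mu$ is semisimple with no compact factor, and no non-zero vector of $\R^d$ has a finite $\Gamma_\mu$-orbit.
\end{enumerate}
Then every $\mu$-stationary measure on $\T^d$ is $\Gamma_\mu$-invariant. Each extremal one is the average of the Haar measures of finitely many torsion cosets. In case {\rm (a)}, every stationary measure is a convex combination of the Haar measure of $\T^d$ and of uniform measures on finite orbits.
\end{mainthm}

Nothing is assumed about the tails or the entropy of $\mu$. When $\Gamma_\mu$ contains a finite index subgroup of $\SL_d(\Z)$, the proof is elementary and its only outside ingredient is Weyl's equidistribution theorem. In general, we use known results on finitely supported measures.

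\medskip

Our second result is a limit theorem for the coefficients. Here a moment condition is needed, and we find the right one.

\begin{mainthm}\label{thm:B}
Let $\mu$ be a probability measure on $\GL_d(\Z)$ with a finite first moment such that $\Gamma_\mu$ is strongly irreducible. Let $v\in\R^d\setminus\Q^d$ and $f\in\Z^d\setminus\{0\}$. Then $\lp f,S_nv\rp$ modulo one converges in law to the uniform distribution on $\T$. More generally, if $h$ is continuous on $\T$ and $\psi_n:\R\to[-1,1]$ are functions whose Lipschitz constants tend to zero, then
\begin{equation}\label{eq:joint}
\lim_{n\to\infty}\E\Big[\psi_n\big(\log|\lp f,S_nv\rp|\big)\Big(h\big(\lp f,S_nv\rp\big)-\int_\T h\Big)\Big]=0 .
\end{equation}

The moment condition is optimal. For any $\omega:[0,\infty)\to[0,\infty)$ with $\omega(t)/t\to0$ as $t\to\infty$, there are a measure $\mu$ with $\Gamma_\mu=\SL_2(\Z)$ and $\int\omega(\log\|g\|)\,\diff\mu(g)<\infty$, and a vector $v\in\R^2\setminus\Q^2$, such that the convergence to the uniform distribution fails for every $f$, even after Ces\`aro averaging.
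\end{mainthm}

In \eqref{eq:joint}, $\psi_n(-\infty)$ may be given any value in $[-1,1]$. The formula says that the fractional part of a coefficient is asymptotically independent of its order of magnitude. For instance, under the hypotheses of \cite{DKW}, the normalized logarithm of the coefficient and its fractional part converge jointly to a Gaussian variable and an independent uniform one.

\medskip

Benoist and Quint \cite{BQ1,BQ2} proved stiffness for compactly supported measures on general homogeneous spaces, and one might expect Theorem \ref{thm:A} to extend in the same way. Our last result shows that it does not.

\begin{mainthm}\label{thm:C}
Consider one of the following actions of a group $\Gamma$ on a space $\Omega$:
\begin{enumerate}
\item $G$ is a connected non-compact simple Lie group with trivial center, $\Gamma$ is a countable Zariski dense subgroup, and $\Omega=G/\Lambda$ for a lattice $\Lambda$ of $G$;
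\item $\Omega=\T^d$, and $\Gamma$ consists of the affine maps $x\mapsto gx+\alpha m$ with $g\in\SL_d(\Z)$ and $m\in\Z^d$, where $\alpha$ is a fixed irrational number.
\end{enumerate}
Then there is a probability measure $\mu$ of finite entropy with $\mu(g)>0$ for all $g\in\Gamma$, and a $\mu$-stationary probability measure on $\Omega$ which is not $\Gamma$-invariant.
\end{mainthm}

Case (1) includes the action of $\SL_d(\Z)$ on the space of unimodular lattices of $\R^d$.

\medskip

\noindent\textbf{Related works.} On the logarithmic scale, the moment assumptions have been lowered considerably since \cite{DKW}. Berry-Esseen bounds under polynomial moments are studied in \cite{CDMP,CSXZ}. P\'eneau \cite{Pe} proved the law of large numbers for the coefficients under a first moment, as well as contraction estimates that need no moment. We do not pursue those questions here.

On the torus, Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} proved stiffness and effective equidistribution under an exponential moment, for semigroups that are proximal and strongly irreducible. Benoist and Quint \cite{BQ1,BQ2,BQ3} treated finitely supported measures in both cases of Theorem \ref{thm:A}, and He and de Saxc\'e \cite{HdS} obtained effective results without proximality. Eskin and Lindenstrauss \cite{EL} classified stationary measures on homogeneous spaces under a finite first moment. All these proofs rely on the linear growth rate of $\log\|S_n\|$, which is lost when the first moment is infinite. To our knowledge, stiffness for arbitrary $\mu$ was open even for $\SL_2(\Z)$.

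Under a first moment, and for semisimple groups with no compact factor, B\'enard and de Saxc\'e \cite{BdS} proved equidistribution in the Ces\`aro sense. B\'enard \cite{Be} removed the averaging when $\mu$ is aperiodic and has two convolution powers that are not mutually singular. Theorem \ref{thm:B} needs neither condition. Its other two assertions, namely \eqref{eq:joint} and the optimality of the first moment, appear to be new.

\medskip

\noindent\textbf{Overview of the proofs.} The starting point is that a coefficient is linear in each factor of the product. Insert a fixed element $u\in\Gamma_\mu$ at a random place in $S_n$. This hardly changes the law of the product, whatever the tails of $\mu$ (Lemma \ref{lem:insertion}). If $S'$ and $S''$ are the products on the two sides of $u$, the coefficient modulo one becomes $y(u)$, where
$$y:M\mapsto\lp f,S'MS''x\rp\in\T$$
is a character of a fixed lattice of matrices. However large $S'$ and $S''$ are, $y$ stays in a fixed compact torus. This compactness replaces the moment assumption. We are now free to average over $u$ with respect to a well-behaved law of our choice, and such averages kill every character of infinite order. Finally, $y(I)$ is again a coefficient of the original walk. For a stationary measure $\nu$, this gives
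$$|\widehat\nu(f)|\leq\nu\big\{x:\ \lp f,x\rp\in\Q/\Z\big\},$$
from which Theorem \ref{thm:A} follows quickly. Theorem \ref{thm:B} uses the same idea at a finite time.

Several ingredients have well-known ancestors. Lemma \ref{lem:insertion} is a finite time form of Furstenberg's observation that the limit of $(g_1\cdots g_nu)_*\nu$ does not depend on $u$, see \cite{Fu63} and \cite[Chapter II]{BL}. Averaging Fourier coefficients along unipotent elements is classical for invariant measures, see \cite{Bu}. The algebra spanned by the semigroup is central in \cite{HdS}, and Lemma \ref{lem:tight} follows the domination argument of \cite{BdS}. For Theorem \ref{thm:C}, we combine the method of records of Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV} (see also \cite{EK}) with mixing of all orders.

\medskip

\noindent\textbf{Organization of the article.} Section \ref{sec:prelim} states the results that we quote and proves an algebraic lemma. Sections \ref{sec:A}, \ref{sec:B} and \ref{sec:C} contain the proofs of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} respectively.

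\medskip

\noindent\textbf{Notations.} We write $\T:=\R/\Z$, $\ee(t):=e^{2\pi it}$ and $\widehat\nu(f):=\int\ee(\lp f,x\rp)\,\diff\nu(x)$. Matrices act on $f$ on the right, so that $\lp fg,x\rp=\lp f,gx\rp$. For $f\in\Z^d$, we set
$$Z_f:=\big\{x\in\T^d:\ \lp f,x\rp\in\Q/\Z\big\}.$$
A \textit{word} is a finite sequence of elements of $\supp\mu$, called its letters. The symbols $\PP$ and $\E$ stand for probability and expectation.

\section{Preliminary results}\label{sec:prelim}

\subsection{Finitely supported walks on tori}

Let $\tau$ be a finitely supported probability measure on $\SL_D(\Z)$, with $D\geq2$. We quote two equidistribution theorems. The first is due to \cite{BFLM} when $\Gamma_\tau$ is proximal.

\begin{theorem}[{\cite[Theorem 1.2]{HdS}}]\label{thm:HdS}
Assume that $\Gamma_\tau$ acts irreducibly on $\R^D$ and has a connected Zariski closure. Then there are $C,c>0$ with the following property. Let $y\in\T^D$, $a\in\Z^D\setminus\{0\}$, $0<t<1/2$ and $k\geq C\log(\|a\|/t)$. If $|\widehat{\tau^{*k}*\delta_y}(a)|\geq t$, then $y$ is within $e^{-ck}$ of a point of $\frac1q\Z^D/\Z^D$ for some integer $1\leq q\leq(\|a\|/t)^C$.
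\end{theorem}

The second is \cite[Theorems 1.1 and 1.2]{BQ3}, applied to the quotient of $\SL_D(\Z)\ltimes\R^D$ by $\SL_D(\Z)\ltimes\Z^D$.

\begin{theorem}\label{thm:BQ}
Assume that the Zariski closure of $\Gamma_\tau$ is connected and semisimple with no compact factor. If $y\in\T^D$ has an infinite $\Gamma_\tau$-orbit, then $\frac1K\sum_{k=1}^K\tau^{*k}*\delta_y$ converges weakly to a probability measure which is invariant under translation by a non-zero $\Gamma_\tau$-invariant subtorus.
\end{theorem}

\subsection{The Zariski closure}

Let $\mu$ be a probability measure on $\GL_d(\Z)$. The Zariski closure of a subsemigroup of $\GL_d(\C)$ is always a group. We denote that of $\Gamma_\mu$ by $H$, and its identity component by $H^\circ$.

\begin{lemma}\label{lem:zariski}
\begin{enumerate}
\item If $\Delta$ is a finite index subgroup of the group generated by $\Gamma_\mu$, then the Zariski closure of $\Gamma_\mu\cap\Delta$ contains $H^\circ$.
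\item There are $\ell\geq1$ and a finite set $\Sigma$ of products of words of length exactly $\ell$, such that the semigroup generated by $\Sigma$ has Zariski closure $H^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $\Delta$ is normal. The image of $\Gamma_\mu$ in the finite quotient is a group. So there are finitely many $b_i\in\Gamma_\mu$ such that every $a\in\Gamma_\mu$ satisfies $ab_i\in\Gamma_\mu\cap\Delta$ for some $i$. Hence finitely many translates of the closure of $\Gamma_\mu\cap\Delta$ cover $H$, and this closure has finite index.

(2) Let $\Gamma'$ be the set of $a\in\Gamma_\mu$ with $a\equiv I$ modulo $3$. For such an $a$, the multiplicative group generated by the eigenvalues consists of algebraic integers congruent to $1$ modulo $3$. It contains no root of unity $\zeta\neq1$, because all conjugates of $(\zeta-1)/3$ have modulus less than one. It follows that the Zariski closure $H_a$ of the powers of $a$ is connected. In particular $H_a\subset H^\circ$, and $H_{a^j}=H_a$ for all $j\geq1$.

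Finitely many connected algebraic subgroups generate a connected algebraic subgroup. Choose $a_1,\ldots,a_r\in\Gamma'$ so that the group generated by the $H_{a_i}$ has maximal dimension. This group contains $\Gamma'$, so it equals $H^\circ$ by (1). Replacing the $a_i$ by suitable powers, we make them products of words of a common length.
\end{proof}

\subsection{The Lyapunov exponent and mixing of all orders}

The following facts go back to Furstenberg \cite{Fu63}, see \cite[Chapter III]{BL} or \cite[Chapter 4]{BQbook}. Positivity holds because a strongly irreducible subsemigroup of $\GL_d(\Z)$ is infinite, hence unbounded.

\begin{proposition}\label{prop:lyap}
Let $\mu$ be a probability measure on $\GL_d(\Z)$ with a finite first moment such that $\Gamma_\mu$ is strongly irreducible. Then $\gamma:=\lim\frac1n\E\log\|S_n\|$ is positive, and $\frac1n\log\|S_nw\|\to\gamma$ in $L^1$, uniformly over unit vectors $w$.
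\end{proposition}

The last result that we need combines the Howe-Moore theorem with a theorem of Mozes.

\begin{theorem}[\cite{Mo}]\label{thm:mozes}
Let $G$ and $\Lambda$ be as in Theorem \ref{thm:C}, and let ${\rm vol}$ be the invariant probability measure on $G/\Lambda$. Let $B_0,\ldots,B_r$ be Borel subsets of $G/\Lambda$. If $h_{i,n}\in G$ satisfy $h_{i,n}^{-1}h_{j,n}\to\infty$ for all $i\neq j$, then ${\rm vol}\big(\bigcap_ih_{i,n}B_i\big)\to\prod_i{\rm vol}(B_i)$.
\end{theorem}

\section{Stiffness on the torus}\label{sec:A}

In this section we prove Theorem \ref{thm:A}. We assume throughout that $\mu$ satisfies (a) or (b).

\subsection{Inserting a word}

Fix integers $L,N\geq1$ and $n\geq N+L$. For $0\leq j<N$, write
$$S_n=S_j'\cdot(g_{n-j}\cdots g_{n-j-L+1})\cdot S_j'',\qquad S_j':=g_n\cdots g_{n-j+1},\quad S_j'':=g_{n-j-L}\cdots g_1.$$
Let $J$ be uniform on $\{0,\ldots,N-1\}$ and independent of the matrices. Put $S':=S_J'$ and $S'':=S_J''$. Note that $S'S''$ has the law of $S_{n-L}$.

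\begin{lemma}\label{lem:insertion}
Let $(a_1,\ldots,a_L)$ be a word, $u:=a_1\cdots a_L$ and $p:=\mu(a_1)\cdots\mu(a_L)$. For every function $F$ on $\GL_d(\Z)$ with $|F|\leq1$,
$$\big|\E\,F(S_n)-\E\,F(S'uS'')\big|\leq\sqrt{\frac{2L}{pN}}.$$
\end{lemma}

\begin{proof}
Let $\chi_j$ be $p^{-1}$ times the indicator function of the event that $(g_{n-j},\ldots,g_{n-j-L+1})$ is the given word. By independence, $\E[F(S_n)\chi_j]=\E\,F(S_j'uS_j'')$. So, with $\chi:=\frac1N\sum_j\chi_j$, the quantity to estimate is at most $\E|\chi-1|$. Each $\chi_j$ has mean $1$ and variance at most $1/p$, and $\chi_i,\chi_j$ are independent when $|i-j|\geq L$. Thus $\chi$ has mean $1$ and variance at most $2L/(pN)$.
\end{proof}

\subsection{Characters of a lattice of matrices}

Fix $\Sigma$ and $\ell$ as in Lemma \ref{lem:zariski}, and let $\kappa$ be the uniform measure on $\Sigma$. Let $E\subset\Mat_d(\R)$ be the linear span of the semigroup generated by $\Sigma$. It is an algebra which contains all real points of $H^\circ$. Set
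$$\oR:=E\cap\Mat_d(\Z),\qquad\X:=\Hom(\oR,\T).$$
Then $\oR$ is a lattice in $E$, and it is stable under multiplication on either side by the elements of $\Sigma$ and their inverses. Since $I$ is primitive in $\oR$, we can fix a basis $M_1=I,M_2,\ldots,M_D$ of $\oR$. It identifies $\X$ with $\T^D$. For a finitely supported probability measure $m$ on $\oR$ and $y\in\X$, put
$$\widehat m(y):=\sum_um(u)\,\ee(y(u)).$$

\begin{proposition}\label{prop:wiener}
There are finitely supported probability measures $m_K$ on $\Gamma_\mu\cap\oR$ such that $\widehat{m_K}(y)\to0$ as $K\to\infty$, for every $y\in\X$ of infinite order.
\end{proposition}

If $\Gamma_\mu$ contains a finite index subgroup of $\SL_d(\Z)$, then $\oR=\Mat_d(\Z)$ and $\Gamma_\mu$ contains all the matrices $I+kqE_{ij}$ with $k\in\Z$ and $i\neq j$, for some $q\geq1$. Here the $E_{ij}$ are the matrix units. In that case, the proposition is given by the next elementary lemma.

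\begin{lemma}\label{lem:weyl}
List the matrices $qE_{ij}$ with $i\neq j$, and repeat the list once, to get a sequence $N_1,\ldots,N_r$. Let $m_K$ be the law of $(I+k_1N_1)\cdots(I+k_rN_r)$, where the $k_i$ are independent and uniform on $\{1,\ldots,K\}$. Then $\widehat{m_K}(y)\to0$ for every $y\in\Hom(\Mat_d(\Z),\T)$ of infinite order.
\end{lemma}

\begin{proof}
The value of $y$ on this product is a polynomial in $k_1,\ldots,k_r$. The coefficients of its non-constant terms include all the $y(qE_{ij})$ with $i\neq j$, and all the $y(q^2E_{ii})$, since $E_{ii}=E_{ij}E_{ji}$. One of them is irrational. Weyl's theorem for polynomials in several variables \cite{We} gives the result.
\end{proof}

In general, we let $\Sigma$ act on both sides of $\oR$. To $a\in\Sigma$ we associate the two automorphisms of $\X$ that send $y$ to $M\mapsto y(aM)$ and to $M\mapsto y(Ma)$. Let $\tau$ be the law of the automorphism obtained by choosing $a$ uniformly and choosing the side with a fair coin. Starting from $I$ and multiplying $k$ times by independent elements of law $\kappa$, on either side, we get a matrix of law $\kappa^{*k}$. Hence
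\begin{equation}\label{eq:two-sided}
\widehat{\kappa^{*k}}(y)=\int_\X\ee\big(y'(I)\big)\,\diff(\tau^{*k}*\delta_y)(y').
\end{equation}
The Zariski closure of $\Gamma_\tau$ consists of the transposes of the maps $M\mapsto hMh'$ with $h,h'\in H^\circ$. It is a quotient of $H^\circ\times H^\circ$, so it is connected. In particular, $\tau$ is carried by $\SL_D(\Z)$.

\begin{lemma}\label{lem:effective}
In case {\rm (a)}, the algebra $E$ acts irreducibly on $\R^d$, and there are $C,c>0$ with the following property. If $0<t<1/2$, $k\geq C\log(1/t)$ and $|\widehat{\kappa^{*k}}(y)|\geq t$, then there is an integer $1\leq q\leq t^{-C}$ such that each $y(M_i)$ is within $e^{-ck}$ of $\frac1q\Z/\Z$.
\end{lemma}

\begin{proof}
An $E$-invariant subspace is preserved by $H^\circ$, so its $\Gamma_\mu$-orbit is finite. By strong irreducibility, it is $0$ or $\R^d$. Thus $E$ has a faithful irreducible module, so it is a simple algebra, and $D\geq2$. The $\Gamma_\tau$-invariant subspaces of $E^*$ are the annihilators of the two-sided ideals of $E$. Therefore $\Gamma_\tau$ is irreducible. We conclude by \eqref{eq:two-sided} and Theorem \ref{thm:HdS}, applied to the frequency $M_1=I$.
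\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wiener}]
In case (a), take $m_K:=\kappa^{*K}$. A point of infinite order is at a positive distance from the finite set of points of order at most $t^{-C}$. So Lemma \ref{lem:effective} gives $\limsup_K|\widehat{m_K}(y)|\leq t$ for every $t$.

In case (b), take $m_K:=\frac1K\sum_{k=1}^K\kappa^{*k}$. We first check that a point $y$ with a finite $\Gamma_\tau$-orbit has finite order. There is a finite index subgroup $\Delta$ of the group generated by $\Sigma$ such that $y(uM-M)=0$ for all $u\in\Delta$ and $M\in\oR$. The group $\Delta$ is Zariski dense in $H^\circ$. Under left multiplication, $E$ is a submodule of $(\R^d)^d$, so it is completely reducible and has no trivial component. Hence the matrices $uM-M$ span $E$. They generate a finite index subgroup of $\oR$, and $y$ has finite order.

Now let $y$ have infinite order. By Theorem \ref{thm:BQ} and \eqref{eq:two-sided}, $\widehat{m_K}(y)$ converges to the integral of $y'\mapsto\ee(y'(I))$ against a measure which is invariant under a non-zero $\Gamma_\tau$-invariant subtorus $Y$. If this character were trivial on $Y$, then by invariance every $y'\in Y$ would vanish on all products of elements of $\Sigma$. These products generate a finite index subgroup of $\oR$, so $Y$ would be finite, a contradiction. Hence the integral is zero.
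\end{proof}

\subsection{Fourier coefficients of stationary measures}

Here is the main step.

\begin{proposition}\label{prop:key}
Every $\mu$-stationary measure $\nu$ on $\T^d$ satisfies $|\widehat\nu(f)|\leq\nu(Z_f)$ for all $f\in\Z^d$.
\end{proposition}

\begin{proof}
Let $x$ have law $\nu$ and let $J$ be uniform on $\{0,\ldots,N-1\}$, with $x$, $J$ and the matrices independent. Let $\lambda_N$ be the law of the random character
$$y:M\mapsto\lp f,S_JMx\rp,\qquad M\in\oR.$$
This is well defined because $S_J$ and $M$ have integer entries. Since $\X$ is compact, a subsequence of $(\lambda_N)$ converges weakly to a probability measure $\lambda$.

Let $u\in\Gamma_\mu\cap\oR$, written as the product of a word of length $L$. Apply Lemma \ref{lem:insertion} with $n=N+L$ and $F(g):=\widehat\nu(fg)$. Stationarity gives both $\E\,F(S_n)=\widehat\nu(f)$ and
$$\E\,F(S'uS'')=\E\,\widehat\nu(fS'u)=\int_\X\ee(y(u))\,\diff\lambda_N(y).$$
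Letting $N\to\infty$ along the subsequence, we obtain
$$\int_\X\ee(y(u))\,\diff\lambda(y)=\widehat\nu(f)\qquad\text{for every }u\in\Gamma_\mu\cap\oR.$$
Average over $u$ with respect to the measure $m_K$ of Proposition \ref{prop:wiener}. By dominated convergence,
$$|\widehat\nu(f)|\leq\limsup_{K\to\infty}\int_\X|\widehat{m_K}|\,\diff\lambda\leq\lambda\{y\text{ has finite order}\}\leq\lambda\{y(I)\in\Q/\Z\}.$$
By stationarity again, $y(I)=\lp f,S_Jx\rp$ has the same law as $\lp f,x\rp$ for every $N$. The map $y\mapsto y(I)$ is continuous, so it also has this law under $\lambda$. The right hand side above is therefore $\nu(Z_f)$.
\end{proof}

\begin{proof}[End of proof of Theorem \ref{thm:A}]
Every stationary measure is a barycenter of extremal ones, so we may assume that $\nu$ is extremal. Let $r\leq d$ be the least dimension of a torsion coset of positive measure. Two distinct torsion cosets of dimension $r$ meet in a finite union of torsion cosets of smaller dimension, which is a null set. Hence the largest measure of an $r$-dimensional torsion coset is attained, by a finite family $\oF$ of cosets. For $B\in\oF$, the identity $\nu(B)=\sum_g\mu(g)\nu(g^{-1}B)$ forces $g^{-1}B\in\oF$ for all $g\in\supp\mu$. So $\Gamma_\mu$ permutes $\oF$. By extremality, $\nu$ is carried by the union of the members of $\oF$.

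These members have equal measures. It thus suffices to show that the restriction of $\nu$ to each $B=z+T\in\oF$ is a multiple of the Haar measure of $B$. Here $T$ is a subtorus and $z$ has finite order. If $r=0$, there is nothing to prove. If $r=d$, then $\nu(Z_f)=0$ for all $f\neq0$, since $Z_f$ is a countable union of proper torsion cosets. So $\nu$ is the Haar measure by Proposition \ref{prop:key}. In case (a) these are the only possibilities, because the Lie algebra of $T$ has a finite orbit.

Suppose now that we are in case (b), with $0<r<d$. In the group generated by $\Gamma_\mu$, let $\Delta$ be the finite index subgroup that fixes $z$ and preserves $T$. Let $\theta$ be the first time $n\geq1$ at which $g_1\cdots g_n\in\Delta$. It is almost surely finite, as the walk on the finite coset space preserves the uniform measure. Let $\mu'$ be the law of $g_1\cdots g_\theta$. For any Borel set $A$, the sequence $(g_1\cdots g_n)_*\nu(A)$ is a bounded martingale. By optional stopping, $\nu$ is $\mu'$-stationary.

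We have $\Gamma_{\mu'}=\Gamma_\mu\cap\Delta$. By Lemma \ref{lem:zariski}(1), the action of $\mu'$ on $T\simeq\T^r$ satisfies (b). Translating the normalized restriction of $\nu$ to $B$ by $-z$ gives a $\mu'$-stationary measure on $T$, which charges no proper torsion coset of $T$. By Proposition \ref{prop:key}, it is the Haar measure of $T$. This completes the proof.
\end{proof}

\section{Limit theorem for the coefficients modulo one}\label{sec:B}

We now prove Theorem \ref{thm:B}, starting with the convergence.

\subsection{Convergence under a first moment}

In this subsection, $\mu$ has a finite first moment and $\Gamma_\mu$ is strongly irreducible. We keep the notation of Section \ref{sec:A}. A linear form $\varphi$ on $E$ defines an element of $\X$ by restriction to $\oR$ and reduction modulo one. We denote this element by $\varphi$ too.

Let $U_k$ be a matrix of law $\kappa^{*k}$, independent of everything else. It is the product of a random word of length $L=k\ell$, drawn from a finite set. Take $N=\lfloor n/2\rfloor$ in Lemma \ref{lem:insertion} and average over this word. For each fixed $k$, we get
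\begin{equation}\label{eq:insert-k}
\lim_{n\to\infty}\ \sup_{|F|\leq1}\big|\E\,F(S_n)-\E\,F(S'U_kS'')\big|=0.
\end{equation}
If $f$ and $w$ are non-zero, then $M\mapsto\lp f,S'MS''w\rp$ is a non-zero linear form on $E$, since $E$ acts irreducibly on $\R^d$.

\begin{lemma}\label{lem:nonvanishing}
Let $0<\ep<1$. For every large enough $k$ there is $\eta>0$ such that
$$\PP\big(|\varphi(U_k)|\leq\eta\|\varphi\|\big)\leq\ep\qquad\text{for all }\varphi\in E^*\setminus\{0\}.$$
Moreover, $\PP(\lp f,S_nw\rp=0)\to0$ uniformly in $f,w\in\R^d\setminus\{0\}$.
\end{lemma}

\begin{proof}
We have
$$\PP(\varphi(U_k)=0)=\lim_{T\to\infty}\frac1T\int_0^T\widehat{\kappa^{*k}}(s\varphi)\,\diff s.$$
Apply Lemma \ref{lem:effective} with $t=\ep/2$, and put $Q:=t^{-C}$. Choose $i$ with $\varphi(M_i)\neq0$. The set of $s$ for which $s\varphi(M_i)$ is within $e^{-ck}$ of a rational number with denominator at most $Q$ has density at most $2Q^2e^{-ck}$. Off this set, the integrand has modulus less than $t$. So $\PP(\varphi(U_k)=0)\leq\ep$ for all $\varphi\neq0$ once $k$ is large.

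Suppose that no $\eta$ works for such a $k$. Then there are forms $\varphi_j$ of norm one with $\PP(|\varphi_j(U_k)|\leq1/j)>\ep$. Since $U_k$ takes finitely many values, a limit point $\varphi$ of this sequence satisfies $\PP(\varphi(U_k)=0)>\ep$, a contradiction. The last assertion follows from \eqref{eq:insert-k}, applied to the indicator function of $\{g:\lp f,gw\rp=0\}$.
\end{proof}

The next lemma is the only place where the first moment is used. For $x\in\T^d\setminus\{0\}$, set $V(x):=-\log\dist(x,0)$.

\begin{lemma}\label{lem:tight}
For every $x\in\T^d\setminus\{0\}$, we have $\sup_n\PP\big(V(S_nx)>s\big)\to0$ as $s\to\infty$.
\end{lemma}

\begin{proof}
Let $Y_m:=\log\|S_m^{-1}\|\geq0$. It is integrable, because $\|g^{-1}\|\leq\|g\|^{d-1}$ on $\GL_d(\Z)$. For all $z\neq0$,
\begin{equation}\label{eq:lip}
V(S_mz)\leq V(z)+Y_m.
\end{equation}
Let $\gamma>0$ be as in Proposition \ref{prop:lyap}. Fix $B>0$ with $\E(Y_1-B)^+\leq\gamma/16$. By subadditivity, $\E(Y_m-mB)^+\leq m\gamma/16$ for all $m$. Put $\delta:=\min(1/2,\gamma/(16B))$. Choose $m$ so that $\PP(\log\|S_mw\|<m\gamma/2)\leq\delta/2$ for all unit vectors $w$. Then choose $A>V(x)$ with $\PP(\|S_m\|\geq e^A/2)\leq\delta/2$.

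Suppose that $V(z)\geq A$, and let $w$ be a shortest lift of $z$ to $\R^d$. Outside an event of probability at most $\delta$, we have $e^{m\gamma/2}\|w\|\leq\|S_mw\|<1/2$, and hence $V(S_mz)-V(z)\leq-m\gamma/2$. Together with \eqref{eq:lip}, this shows that $V(S_mz)-V(z)$ is stochastically dominated by the variable $\xi\geq-m\gamma/2$ defined by
$$\PP(\xi>s)=\min\big(\delta,\PP(Y_m>s)\big)\qquad\text{for }s\geq-m\gamma/2.$$
The law of $\xi$ does not depend on $z$, and
$$\E\,\xi\leq-(1-\delta)\frac{m\gamma}2+\delta mB+\E(Y_m-mB)^+\leq-\frac{m\gamma}8.$$

Let $T_j:=Y_m+\xi_2+\cdots+\xi_j$, where the $\xi_i$ are copies of $\xi$ and all the summands are independent. Let $\theta$ be the first $j\geq1$ with $T_j<0$. By Wald's identity, $\E\,\theta<\infty$. Start the $m$-step chain at a point where $V<A$. By stochastic domination, it can be coupled with $(T_j)$ so that the value of $V$ after $j$ steps is at most $A+T_j$, as long as the chain has not returned to $\{V<A\}$. For $s\geq A$, we decompose according to the last visit to $\{V<A\}$ before time $k$, and obtain
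$$\PP\big(V(S_{km}x)>s\big)\leq\sum_{j\geq1}\PP(\theta>j,\ T_j>s-A).$$
The right hand side does not depend on $k$. It tends to zero as $s\to\infty$ by dominated convergence. The times that are not multiples of $m$ are handled by \eqref{eq:lip}.
\end{proof}

Fix $v\in\R^d\setminus\Q^d$. Let $\oL$ be the set of weak limit points of the laws of $S_nv$ on $\T^d$. It is compact. Since $\rho\mapsto\mu*\rho$ is weakly continuous, each $\rho\in\oL$ equals $\mu*\rho'$ for some $\rho'\in\oL$.

\begin{lemma}\label{lem:no-rational}
We have $\rho(Z_f)=0$ for all $\rho\in\oL$ and $f\in\Z^d\setminus\{0\}$.
\end{lemma}

\begin{proof}
For each integer $q\geq1$, the image of $qv$ in $\T^d$ is non-zero. Lemma \ref{lem:tight} applied to it shows that no element of $\oL$ charges the points killed by $q$. So the elements of $\oL$ are carried by points of infinite order.

If $x$ has infinite order, then $\{f'\in\Z^d:x\in Z_{f'}\}$ is a subgroup of rank less than $d$. It is therefore orthogonal to some $w_x\in\R^d\setminus\{0\}$. Writing $\rho=\mu^{*n}*\rho_n$ with $\rho_n\in\oL$, we get
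$$\rho(Z_f)=\int\PP(x\in Z_{fS_n})\,\diff\rho_n(x)\leq\sup_{w\neq0}\PP\big(\lp f,S_nw\rp=0\big).$$
This tends to zero by Lemma \ref{lem:nonvanishing}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:joint}]
By density of trigonometric polynomials, we may take $h(t)=\ee(jt)$ with $j\neq0$. Replacing $f$ by $jf$ and translating $\psi_n$, we may take $j=1$. So we must show that $\E\,F_n(S_n)\to0$, where
$$F_n(g):=\psi_n\big(\log|\lp f,gv\rp|\big)\,\ee\big(\lp f,gv\rp\big).$$

Fix $0<\ep<1/2$ and a large $k$. Condition on $S'$ and $S''$, and put $\varphi(M):=\lp f,S'MS''v\rp$. By Lemma \ref{lem:nonvanishing}, outside an event of conditional probability at most $\ep$, the difference $\log|\varphi(U_k)|-\log\|\varphi\|$ is bounded by a constant that does not depend on $n$ or $\varphi$. The Lipschitz constant of $\psi_n$ tends to zero, so
$$\Big|\E\big[F_n(S'U_kS'')\,\big|\,S',S''\big]\Big|\leq\big|\widehat{\kappa^{*k}}(\varphi)\big|+2\ep+o(1)$$
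as $n\to\infty$, uniformly in $S'$ and $S''$.

Let $B_k$ be the closed set of $x\in\T^d$ such that $\lp f,x\rp$ is within $e^{-ck}$ of a rational number with denominator at most $\ep^{-C}$. Since $\varphi(I)=\lp f,S'S''v\rp$, Lemma \ref{lem:effective} gives $|\widehat{\kappa^{*k}}(\varphi)|<\ep$ unless $S'S''v\in B_k$. Recall that $S'S''$ has the law of $S_{n-k\ell}$. Using \eqref{eq:insert-k}, we obtain
$$\limsup_{n\to\infty}|\E\,F_n(S_n)|\leq3\ep+\sup_{\rho\in\oL}\rho(B_k).$$

The last term tends to zero as $k\to\infty$. Indeed, suppose that $\rho_k\in\oL$ satisfy $\rho_k(B_k)\geq\delta>0$ for infinitely many $k$. The $B_k$ are closed and decreasing, so a limit point of these $\rho_k$ gives mass at least $\delta$ to $\bigcap_kB_k\subset Z_f$. This contradicts Lemma \ref{lem:no-rational}. Since $\ep$ is arbitrary, \eqref{eq:joint} follows.
\end{proof}

\subsection{Optimality of the first moment}

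For an integer $N\geq4$, consider
$$b(N):=\begin{pmatrix}N&N^2+1\\N^3-1&N^4+N^2-N\end{pmatrix}.$$
It has determinant one and norm at most $N^5$.

\begin{lemma}\label{lem:lacunary}
Every closed interval of length at least $2/N$ contains a non-degenerate closed interval of numbers $\alpha$ such that all the entries of $\alpha\,b(N)$ are within $4/N$ of an integer.
\end{lemma}

\begin{proof}
The entries $n_1<n_2<n_3<n_4$ satisfy $n_1=N$ and $n_{i+1}\geq Nn_i/2$. Any closed interval of length at least $2/n_i$ contains a closed interval of length $4/(Nn_i)$ on which $\alpha n_i\in\Z+[0,4/N]$. Since $4/(Nn_i)\geq2/n_{i+1}$, we can apply this for $i=1,2,3,4$ in turn.
\end{proof}

\begin{proof}[End of proof of Theorem \ref{thm:B}]
We choose integers $N_1<N_2<\cdots$ inductively, and set
$$b_k:=b(N_k),\qquad p_k:=\frac{100^k}{\log N_k}.$$
If the $N_k$ grow fast enough, then $p_1\leq1/4$ and $p_{k+1}\leq p_k/2$. We can also ensure that $p_k\,\omega(\log\|b_k\|)\leq2^{-k}$, because $\log\|b_k\|\leq5\log N_k$ and $\omega(t)/t\to0$. At the same time, we use Lemma \ref{lem:lacunary} to build nested closed intervals, shrinking the $k$-th one to avoid the $k$-th rational number. This gives an irrational $\alpha$ such that, for every $k$,
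$$\alpha\,b_k\in\Mat_2(\Z)+\Xi_k\qquad\text{with }\|\Xi_k\|\leq8/N_k.$$

Let $\mu_0$ be uniform on the four matrices $I\pm E_{12}$ and $I\pm E_{21}$. They generate $\SL_2(\Z)$ as a semigroup and satisfy $\log\|g\|\leq1$. Define
$$\mu:=p_0\mu_0+\sum_{k\geq1}p_k\delta_{b_k},\qquad p_0:=1-\sum_{k\geq1}p_k\geq\frac12,\qquad v:=(\alpha,0).$$
Then $\int\omega(\log\|g\|)\,\diff\mu<\infty$. We say that $b_k$ has level $k$, and that the matrices in the support of $\mu_0$ have level $0$.

Let $1/(2p_k)\leq n\leq1/p_k$. Consider the event that exactly one of $g_1,\ldots,g_n$ has level $k$ and all the others have a lower level. Its probability is at least $np_k(1-2p_k)^{n}\geq e^{-4}/2$. Conditionally on this event, each of the other factors satisfies
$$\E\log\|g_j\|\leq2\Big(1+5\sum_{1\leq i<k}100^i\Big)\leq22\cdot100^{k-1}.$$
So the sum of these non-negative logarithms has conditional mean at most $\frac{22}{100}\log N_k$. By Markov's inequality, it is at most $\frac12\log N_k$ with conditional probability at least $1/2$. In that case $S_n=P'b_kP''$, with integer matrices $P',P''$ such that $\|P'\|\,\|P''\|\leq N_k^{1/2}$. Modulo $\Z^2$, the vector $S_nv$ is the first column of $P'\Xi_kP''$. Thus
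$$\PP\Big(\dist(S_nv,\Z^2)\leq8N_k^{-1/2}\Big)\geq\frac{e^{-4}}4\qquad\text{whenever }\frac1{2p_k}\leq n\leq\frac1{p_k}.$$
Hence, for every $f$, the laws of $\lp f,S_nv\rp$ modulo one have a limit point with an atom at $0$, and so do their Ces\`aro averages. The theorem is proved.
\end{proof}

\section{Failure of stiffness on other homogeneous spaces}\label{sec:C}

This section proves Theorem \ref{thm:C}. We first give a general criterion, and then check it for the two actions.

\begin{proposition}\label{prop:records}
Let a countable group $\Gamma$ act by homeomorphisms on a complete separable metric space $\Omega$. Let $x_0$ be a point which is not fixed by $\Gamma$. Assume that, for every finite set $W\subset\Gamma$ and every neighborhood $O$ of $x_0$, there is $b\in\Gamma$ with $bWx_0\subset O$. Then the conclusion of Theorem \ref{thm:C} holds.
\end{proposition}

\begin{proof}
Enumerate $\Gamma$ as $a_1,a_2,\ldots$ We define $b_1,b_2,\ldots\in\Gamma$ inductively. Let $W_k$ be the finite set of products of at most $k$ elements of $\{a_j,b_j:j<k\}$, the identity included. By the hypothesis and the continuity at $x_0$ of the elements of $W_k$, we can choose $b_k$ such that
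\begin{equation}\label{eq:bk}
\dist(w\,b_k\,w'x_0,\ w\,x_0)\leq2^{-k}\qquad\text{for all }w,w'\in W_k.
\end{equation}
To draw a letter, first draw a level $k\geq1$ with probability $p_k$ proportional to $k^{-3/2}$. Then take $a_k$ (type $a$) with probability $2^{-k}$, and $b_k$ (type $b$) otherwise. The law $\mu$ of this letter charges every element of $\Gamma$. Its entropy is at most that of $(p_k)$ plus $\log2$, so it is finite. Note that $q_k:=\sum_{j\geq k}p_j$ is comparable to $k^{-1/2}$.

Draw independent letters $g_1,g_2,\ldots$ and let $K_n$ be the highest level among the first $n$. Call $n$ \textit{regular} if $K_n\geq n$, exactly one of the first $n$ letters has level $K_n$, and this letter has type $b$. The following three probabilities are summable in $n$ or $k$:
\begin{itemize}
\item the event $K_n<n$ has probability $(1-q_n)^n$;
\item the first two letters of level at least $k$ both have level $k$ with probability $(p_k/q_k)^2$;
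\item the first letter of level $k$ has type $a$ with probability $2^{-k}$.
\end{itemize}
By the Borel-Cantelli lemma, almost surely all large $n$ are regular. Moreover, given that $g_1$ has level $k$ and type $b$, the probability that some $n\geq1$ is not regular is at most
\begin{equation}\label{eq:irregular}
\sum_{n>k}(1-q_n)^{n-1}+\frac{p_k}{q_k}+\sum_{j>k}\Big(\frac{p_j^2}{q_j^2}+2^{-j}\Big),
\end{equation}
which tends to zero as $k\to\infty$.

Put $x_n:=g_1\cdots g_nx_0$. Let $1=n_1<n_2<\cdots$ be the times at which $K_n$ takes a new value, and let $k_1<k_2<\cdots$ be these values. If $n$ is regular and $n_i\leq n<n_{i+1}$, then $g_1\cdots g_n=w\,b_{k_i}w'$, where $w=g_1\cdots g_{n_i-1}$ and both $w$ and $w'$ lie in $W_{k_i}$. By \eqref{eq:bk},
$$\dist(x_n,x_{n_i-1})\leq2^{-k_i}.$$
Applying this in particular to $n=n_{i+1}-1$, we see that $(x_n)$ is almost surely a Cauchy sequence. Its limit satisfies $x_\infty(g_1,g_2,\ldots)=g_1\,x_\infty(g_2,g_3,\ldots)$, so the law $\nu$ of $x_\infty$ is $\mu$-stationary. When all times are regular, we have $\dist(x_\infty,x_0)\leq2^{1-k_1}$. By \eqref{eq:irregular}, it follows that $x_0\in\supp\nu$.

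For a bounded continuous function $h$ on $\Omega$, martingale convergence gives
$$\int h\,\diff\big((g_1\cdots g_n)_*\nu\big)=\E\big[h(x_\infty)\,\big|\,g_1,\ldots,g_n\big]\longrightarrow h(x_\infty)\qquad\text{almost surely.}$$
If $\nu$ were invariant, every $h(x_\infty)$ would be almost surely constant. Then $\nu$ would be a Dirac mass, necessarily at $x_0$. This is impossible, as $x_0$ is not fixed by $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:conjugates}
Let $G$ and $\Gamma$ be as in case {\rm (1)} of Theorem \ref{thm:C}, and let $\oF\subset G\setminus\{1\}$ be finite. There are $b_n\in\Gamma$ with $b_n\to\infty$ and $b_ngb_n^{-1}\to\infty$ for all $g\in\oF$.
\end{lemma}

\begin{proof}
A Zariski dense subgroup of $G$ is unbounded, so there are $c_n\in\Gamma$ with $c_n\to\infty$. For $g\in\oF$, let $E_g$ be the linear span of the operators $\Ad(hgh^{-1})$ with $h\in G$. The group $G$ acts on $E_g$ by conjugation. This representation is non-trivial because $g$ is not central. As $G$ is simple, the norm of $c_n$ acting on $E_g$ tends to infinity. Divide this operator by its norm. Along a subsequence, the result converges to a non-zero endomorphism $\Phi_g$ of $E_g$, for every $g\in\oF$.

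The condition $\Phi_g\big(\Ad(hgh^{-1})\big)\neq0$ defines a non-empty Zariski open set of elements $h\in G$. Since $G$ is connected and $\Gamma$ is Zariski dense, some $h\in\Gamma$ satisfies this condition for all $g\in\oF$. We take $b_n:=c_nh$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Consider case (1). For a finite set $W\subset\Gamma$ and a non-empty open set $O\subset\Omega$, let
$$\Omega(W,O):=\{x\in\Omega:\ bWx\subset O\text{ for some }b\in\Gamma\}.$$
This set is open, and we claim that it is dense. Let $O'$ be a non-empty open set, and let $(b_n)$ be given by Lemma \ref{lem:conjugates} for $\oF=WW^{-1}\setminus\{1\}$. Theorem \ref{thm:mozes} applies to the identity together with the elements $(b_nw)^{-1}$, $w\in W$. It gives
$${\rm vol}\Big(O'\cap\bigcap_{w\in W}(b_nw)^{-1}O\Big)\longrightarrow{\rm vol}(O')\,{\rm vol}(O)^{|W|}>0,$$
which proves the claim. By Baire's theorem, some $x_0$ belongs to $\Omega(W,O)$ for all finite $W$ and all $O$ in a countable basis of open sets. The orbit of $x_0$ is dense, so $x_0$ is not fixed. Proposition \ref{prop:records} applies.

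In case (2), take $x_0=0$. It is not fixed, and its orbit is the image of $\alpha\Z^d$ in $\T^d$. If $\varphi$ is a non-zero integer linear form on $\Mat_d(\Z)$, then $\alpha\varphi$ is a character of infinite order. By Lemma \ref{lem:weyl} with $q=1$ and Weyl's criterion, when $u$ has law $m_K$ the matrix $\alpha u$ equidistributes modulo $\Mat_d(\Z)$ as $K\to\infty$. So there are $u\in\SL_d(\Z)$ with $\alpha u$ arbitrarily close to an integer matrix. Such elements send any given finite subset of $\alpha\Z^d$ arbitrarily close to $0$ in $\T^d$. Proposition \ref{prop:records} applies again, and the proof is complete.
\end{proof}

\end{document}
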